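\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Sharp Sobolev inequalities for powers of the Dirac operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

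\begin{document}

\begin{abstract}
We find the best constant and all optimizers in the conformally invariant Sobolev inequality for the Dirac operator of order $s$ on $\R^n$, for every real $1\leq s\leq n-1$ and in an explicit range below one. This is a spinorial counterpart of Lieb's sharp Hardy--Littlewood--Sobolev inequality. It extends the B\"ar--Hijazi inequality on the sphere to every conformally covariant power of the Dirac operator whose order is less than the dimension. We also show that the standard bubbles are the only stable solutions of the associated critical equation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

The subject of this paper is the conformally invariant inequality
\begin{equation}\label{eq:sob}
S\,\Big|\int_{\R^n}\langle\psi,\cD_s\psi\rangle\,dx\Big|\leq\|\cD_s\psi\|_p^2\,,\qquad p:=\frac{2n}{n+s}\,,
\end{equation}
for the \emph{Dirac operator of order $s$},
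$$
\cD_s:=\cD\,(-\Delta)^{(s-1)/2}\,,
$$
together with its Euler--Lagrange equation
\begin{equation}\label{eq:crit}
\cD_s\psi=|\psi|^{q-2}\psi\quad\text{on}\ \R^n\,,\qquad q:=\frac{2n}{n-s}\,.
\end{equation}
Throughout, $n\geq2$ and $0<s<n$. If $s$ is an odd integer, then $\cD_s$ is the differential operator $\cD^s$.

We ask two questions. What are the best constant and the optimizers in \eqref{eq:sob}? And which solutions of \eqref{eq:crit} are stable? For scalar functions, Lieb \cite{Li} answered the first question for all orders in 1983. For spinors the answer was known, as far as we are aware, only for $s=1$. In that case the constant comes from the inequalities of Hijazi \cite{Hi} and B\"ar \cite{Ba}, the optimizers were classified in \cite{Am,BMW}, and a quantitative version was proved in \cite{WZ1}.

Let us fix the notation. We take any Hermitian $N\times N$ matrices $\alpha_1,\ldots,\alpha_n$ with $\alpha_j\alpha_k+\alpha_k\alpha_j=2\delta_{j,k}$ and set $\cD=-\I\ba\cdot\nabla$. The inner product on $\C^N$ is antilinear in its first argument, and $\|\cdot\|$ without a subscript is the operator norm. The Green's function of $\cD_s$ is
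$$
\cG_s(x):=c_{n,s}\,\frac{\I\ba\cdot x}{|x|^{n-s+1}}\,,\qquad c_{n,s}:=\frac{\Gamma(\frac{n-s+1}2)}{2^s\pi^{n/2}\,\Gamma(\frac{s+1}2)}\,.
$$
We put
$$
\Lambda:=\frac{\Gamma(\frac{n+1+s}2)}{\Gamma(\frac{n+1-s}2)}\,,\qquad S_{n,s}:=\Lambda\,|\Sph^n|^{s/n}\,.
$$
Our assumption on the order is
\begin{equation}\label{eq:range}
0<s\leq n-1\qquad\text{and}\qquad\theta:=s(n+s)-(n-1)>0\,.
\end{equation}
It holds for all $1\leq s\leq n-1$.

We state our first result in terms of $f=\cD_s\psi$. By Lemma \ref{lem:integral} below, it says that the best constant in \eqref{eq:sob} is $S_{n,s}$.

\begin{thm}\label{thm:main}
Assume \eqref{eq:range}. Then for all $f\in L^p(\R^n,\C^N)$,
\begin{equation}\label{eq:hls}
\Big|\iint_{\R^n\times\R^n}\langle f(x),\cG_s(x-y)f(y)\rangle\,dx\,dy\Big|\leq S_{n,s}^{-1}\,\|f\|_p^2\,.
\end{equation}
Equality holds if and only if, for some $a\in\R^n$, $\lambda>0$, $\xi\in\C^N$ and one of the two signs,
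\begin{equation}\label{eq:opt}
f(x)=\frac{\lambda\pm\I\ba\cdot(x-a)}{(\lambda^2+|x-a|^2)^{(n+s+1)/2}}\,\xi\,.
\end{equation}
\end{thm}

\begin{remark}\label{rem:open}
Assumption \eqref{eq:range} leaves out the two intervals
$$
0<s\leq\tfrac12\big(\sqrt{n^2+4n-4}-n\big)\qquad\text{and}\qquad n-1<s<n\,.
$$
Neither contains an integer, so the problem is settled for all integer orders. We expect the theorem to remain true in these intervals, but we do not prove this.
\end{remark}

Inequality \eqref{eq:sob} should be distinguished from the norm inequality $\|\psi\|_q\leq C\|\cD\psi\|_p$ for $s=1$. The spinors corresponding to \eqref{eq:opt} are not optimal in the latter \cite{WZ1,BM}, and its sharp form in dimensions $2$, $3$ and $4$ is due to Seo \cite{Se}.

We turn to equation \eqref{eq:crit}. For $\psi\in L^q$ and $f\in L^p$ we say that $\cD_s\psi=f$ holds \emph{weakly} if
\begin{equation}\label{eq:weak}
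\int_{\R^n}\langle\cD_s\phi,\psi\rangle\,dx=\int_{\R^n}\langle\phi,f\rangle\,dx\qquad\text{whenever}\ \widehat\phi\in C_c^\infty(\R^n\setminus\{0\},\C^N)\,.
\end{equation}
When $s$ is an odd integer, every distributional solution has this property. The energy functional of \eqref{eq:crit} has infinite Morse index at every solution. We therefore define stability through the dual quotient
$$
\cQ(f):=\|f\|_p^{-2}\int_{\R^n}\langle f,\cG_s*f\rangle\,dx\,.
$$
A weak solution $\psi\not\equiv0$ of \eqref{eq:crit} is called \emph{stable} if $f=|\psi|^{q-2}\psi$ satisfies
$$
\cQ\big((1+tA)f\big)\leq\cQ(f)+o(t^2)\qquad\text{as}\ t\to0
$$
for every bounded measurable function $A:\R^n\to\C^{N\times N}$. This is the case, in particular, if $f$ is a local maximizer of $\cQ$.

\begin{thm}\label{thm:class}
Assume \eqref{eq:range} and let $0\not\equiv\psi\in L^q(\R^n,\C^N)$ be a weak solution of \eqref{eq:crit}. Then $\int_{\R^n}|\psi|^q\,dx\geq S_{n,s}^{n/s}$, and the following are equivalent.
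\begin{enumerate}
\item $\int_{\R^n}|\psi|^q\,dx=S_{n,s}^{n/s}$.
\item $\psi$ is stable.
\item For some $a\in\R^n$, $\lambda>0$ and $\xi\in\C^N$ with $|\xi|=1$,
\begin{equation}\label{eq:bubble}
\psi(x)=\Lambda^{\frac{n-s}{2s}}(2\lambda)^{\frac{n-s}2}\,\frac{\lambda+\I\ba\cdot(x-a)}{(\lambda^2+|x-a|^2)^{(n-s+1)/2}}\,\xi\,.
\end{equation}
\end{enumerate}
Conversely, every spinor \eqref{eq:bubble} is a weak solution.
\end{thm}

For $s=1$ the energy bound is in \cite{Is}. Borrelli and Frank \cite{BF} classified the solutions of Soler--Wakano form, and the equivalence of (1) and (3) is the theorem of Borrelli, Malchiodi and Wu \cite{BMW}. The equivalence with (2) seems to be new even in this case. Some hypothesis like (1) or (2) is needed, since there are excited states \cite{BF}.

The kernel $\cG_s$ is odd and matrix-valued, and the quadratic form in \eqref{eq:hls} is indefinite. Rearrangement is therefore not available. For $s=1$ one reduces to a scalar problem by means of the Schr\"odinger--Lichnerowicz formula, and we know of no substitute for this step at other orders.

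As in \cite{BF}, we work with an integral equation and turn infinity into an ordinary point by a Kelvin transform for spinors. We apply this transform in $\R^{n+1}$. It carries the problem to $\Sph^n$ and turns the expected optimizers into constants. On the sphere we follow the scheme of Frank and Lieb \cite{FL}, which has its roots in \cite{He,CY}: one fixes the center of mass and then examines the second variation. The passage through subcritical exponents is borrowed from Hang and Yang \cite{HY}.

The scalar multipliers of \cite{FL} do not give the sharp bound for spinors. We use instead two families of Clifford-valued multipliers, one of which arises by differentiating Kelvin transforms with respect to their center. For $s=1$ the corresponding null directions at a Killing spinor appear in \cite{WZ1}. Our main observation is that the two families bound the indefinite form, from above and from below, by the same positive scalar form. A related sharp inequality with an indefinite form, for the first order operator curl, was recently proved by Wang and Zhang \cite{WZ2}.

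\subsection{First motivation: Conformal powers of the Dirac operator}

Let $s<n$ be a positive odd integer. Every Riemannian spin manifold $(M^n,g)$ carries a formally self-adjoint differential operator $P_s^g$ of order $s$, acting on spinors, which satisfies
\begin{equation}\label{eq:cov}
P_s^{\rho^2g}=\rho^{-(n+s)/2}\,P_s^g\,\rho^{(n-s)/2}
\end{equation}
and equals $\cD^s$ for the Euclidean metric \cite{HS,GMP,Fi}. These are the spinorial analogues of the Yamabe, Paneitz and GJMS operators. On the unit sphere, with Dirac operator $D$, one has $P_s=\prod_{|j|\leq(s-1)/2}(D+j)$; see \cite{BO,ES}. Since $n/2$ is an eigenvalue of $D$, the number $\Lambda$ is an eigenvalue of $P_s$.

The Yamabe problem for operators of this kind, including those of fractional order, was introduced by Maalaoui \cite{Ma}. As usual in such problems, the value on the sphere is the threshold for compactness. Theorem \ref{thm:main} computes this value and has the following consequence.

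\begin{corollary}\label{cor:eig}
Let $s<n$ be a positive odd integer and let $g$ be a metric on $\Sph^n$ conformal to the round one. Then every eigenvalue $\mu$ of $P_s^g$ satisfies
$$
|\mu|\,\operatorname{Vol}(\Sph^n,g)^{s/n}\geq S_{n,s}\,.
$$
Equality holds for some eigenvalue if and only if $g$ has constant sectional curvature.
\end{corollary}

For $s=1$ this is the B\"ar--Hijazi inequality on the sphere. For $s=3$ the constant is $\frac18n(n^2-4)|\Sph^n|^{3/n}$.

\subsection{Second motivation: Zero modes}

Frank and Loss \cite{FLo1,FLo2} found sharp conditions on the size of a scalar or a vector potential that supports a zero mode of $\cD$. We obtain such a condition for $\cD_s$ and arbitrary matrix potentials. We write $\|V\|_{n/s}$ for the $L^{n/s}$ norm of $x\mapsto\|V(x)\|$.

\begin{corollary}\label{cor:zero}
Assume \eqref{eq:range} and let $V\in L^{n/s}(\R^n,\C^{N\times N})$. If $\cD_s\psi=V\psi$ has a weak solution $0\not\equiv\psi\in L^q(\R^n,\C^N)$, then
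$$
\|V\|_{n/s}\geq S_{n,s}\,.
$$
If $V$ is scalar, real and of one sign, then equality holds if and only if
$$
|V(x)|=\Lambda\Big(\frac{2\lambda}{\lambda^2+|x-a|^2}\Big)^s\qquad\text{for some}\ a\in\R^n,\ \lambda>0\,.
$$
These potentials do support a zero mode.
\end{corollary}

\subsection{Outline of the paper}

Section \ref{sec:integral} identifies weak solutions with solutions of an integral equation. In Section \ref{sec:kelvin} we move to the sphere and discuss the center of mass. Section \ref{sec:second} contains the main estimate, Proposition \ref{prop:key}. From it we deduce Theorem \ref{thm:main} in Section \ref{sec:sharp} and Theorem \ref{thm:class} in Section \ref{sec:class}. The two corollaries are proved in Section \ref{sec:zero}.

\section{An integral equation}\label{sec:integral}

Since $\|\cG_s(x)\|=c_{n,s}|x|^{s-n}$, the Hardy--Littlewood--Sobolev inequality shows that convolution with $\cG_s$ is bounded from $L^p$ to $L^q$. The sharp constant in that inequality will not be needed. Note that $1/p+1/q=1$ and that $\cG_s(x)^*=\cG_s(-x)$. Hence the double integral in \eqref{eq:hls} converges absolutely and is real.

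The next lemma extends \cite[Section 2]{BF} to general $s$.

\begin{lemma}\label{lem:integral}
Let $f\in L^p(\R^n,\C^N)$. Then $\psi=\cG_s*f$ is the unique element of $L^q(\R^n,\C^N)$ for which $\cD_s\psi=f$ holds weakly.
\end{lemma}

\begin{proof}
By \cite[Chapter III, Section 3.3]{St}, convolution with $\cG_s$ is the Fourier multiplier $\ba\cdot k/|k|^{s+1}$. This is the inverse of the symbol $\ba\cdot k\,|k|^{s-1}$ of $\cD_s$. So for $\phi$ as in \eqref{eq:weak}, Fubini's theorem gives
$$
\int_{\R^n}\langle\cD_s\phi,\cG_s*f\rangle\,dx=\int_{\R^n}\langle\cG_s*\cD_s\phi,f\rangle\,dx=\int_{\R^n}\langle\phi,f\rangle\,dx\,.
$$
The operator $\cD_s$ maps the class of test functions in \eqref{eq:weak} onto itself. The difference of two weak solutions therefore has Fourier transform supported at the origin. It is a polynomial in $L^q$, hence zero.
\end{proof}

\section{The Kelvin transform}\label{sec:kelvin}

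For $z=(z',z_{n+1})\in\R^{n+1}$ let
$$
\tau(z):=z_{n+1}+\I\ba\cdot z'\,,\qquad\gamma(z):=\begin{pmatrix}0&\tau(z)^*\\ \tau(z)&0\end{pmatrix}=\sum_{j=1}^{n+1}z_j\gamma_j\,.
$$
The $\gamma_j$ are Hermitian $2N\times2N$ matrices, and $\gamma(z)\gamma(w)+\gamma(w)\gamma(z)=2\,z\cdot w$. We identify $\C^N$ with the first summand of $\C^N\oplus\C^N$. A product $\gamma(z)\gamma(w)$ preserves this summand and acts on it as $\tau(z)^*\tau(w)$. In this sense we regard such products as $N\times N$ matrices.

Let $e=(0,\ldots,0,1)$ and view $\R^n$ as the hyperplane $\{z_{n+1}=0\}$. Inversion in the sphere of radius $\sqrt2$ about $-e$ restricts to the stereographic map
$$
\cS(x)=-e+2\,\frac{x+e}{|x+e|^2}=\Big(\frac{2x}{1+|x|^2},\frac{1-|x|^2}{1+|x|^2}\Big)\in\Sph^n\,.
$$
With $J(x):=2/(1+|x|^2)$, its Jacobian is $J^n$, and $|\cS(x)-\cS(y)|^2=J(x)J(y)|x-y|^2$. The \emph{Kelvin transform} of $f:\R^n\to\C^N$ is the function $F:\Sph^n\to\C^N$ defined by
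\begin{equation}\label{eq:kelvin}
f(x)=J(x)^{(n+s)/2}\,U(x)\,F(\cS(x))\,,\qquad U(x):=\tau\Big(\frac{x+e}{|x+e|}\Big)=\frac{1+\I\ba\cdot x}{\sqrt{1+|x|^2}}\,.
\end{equation}
The matrices $U(x)$ are unitary. Constant functions $F$ correspond to \eqref{eq:opt} with $a=0$, $\lambda=1$ and the upper sign.

Integrals and norms on $\Sph^n$ refer to the uniform \emph{probability} measure $\sigma$, and $\overline F:=\int F\,d\sigma$ denotes the mean. We abbreviate
$$
m:=n+s\,,\qquad\nu:=n-s-1\,,\qquad M(\omega,\eta):=1-\gamma(\omega)\gamma(\eta)\,,
$$
and define
$$
\cE(\tilde F,F):=\iint\frac{\langle\tilde F(\omega),M(\omega,\eta)F(\eta)\rangle}{|\omega-\eta|^{\nu+2}}\,d\sigma(\omega)\,d\sigma(\eta)\,,\qquad\cE(F):=\cE(F,F)\,.
$$
Here $M(\omega,\eta)^*=M(\eta,\omega)$ and
\begin{equation}\label{eq:M}
M+M^*=M^*M=|\omega-\eta|^2\,.
\end{equation}
Thus $\cE$ is Hermitian and its kernel has norm $|\omega-\eta|^{s-n}$. Finally, a beta integral gives
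$$
\kappa:=\int\frac{d\sigma(\eta)}{|\omega-\eta|^{\nu}}=\frac{2^s\,\Gamma(\frac{n+1}2)\,\Gamma(\frac{s+1}2)}{\sqrt\pi\,\Gamma(\frac{n+s+1}2)}\,,\qquad\text{so that}\qquad c_{n,s}|\Sph^n|=\frac2{\kappa\Lambda}\,.
$$

\begin{lemma}\label{lem:kelvin}
The map $f\mapsto F$ is a bijection from $L^p(\R^n,\C^N)$ to $L^p(\Sph^n,\C^N)$, and
\begin{align}
\int_{\R^n}\langle\tilde f,|f|^{p-2}f\rangle\,dx&=|\Sph^n|\int\langle\tilde F,|F|^{p-2}F\rangle\,d\sigma\,,\label{eq:norm}\\
\int_{\R^n}\langle\tilde f,\cG_s*f\rangle\,dx&=\frac{2|\Sph^n|}{\kappa\Lambda}\,\cE(\tilde F,F)\,.\label{eq:form}
\end{align}
Moreover, for every constant $\zeta\in\C^N$,
\begin{equation}\label{eq:const}
\cE(F,\zeta)=\tfrac\kappa2\,\langle\overline F,\zeta\rangle\,.
\end{equation}
\end{lemma}

\begin{proof}
The first assertion and \eqref{eq:norm} follow by a change of variables, because $pm/2=n$.

Let $\omega=\cS(x)$ and $\eta=\cS(y)$. Then $\tau(\omega)=U(x)^2$ and $\tau(\eta)=U(y)^2$, so
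$$
U(x)M(\omega,\eta)U(y)^*=U(x)U(y)^*-U(x)^*U(y)=\sqrt{J(x)J(y)}\ \I\ba\cdot(x-y)\,.
$$
Consequently,
$$
\frac{\langle\tilde f(x),\I\ba\cdot(x-y)f(y)\rangle}{|x-y|^{n-s+1}}=J(x)^nJ(y)^n\,\frac{\langle\tilde F(\omega),M(\omega,\eta)F(\eta)\rangle}{|\omega-\eta|^{\nu+2}}\,,
$$
and integration gives \eqref{eq:form}.

To prove \eqref{eq:const}, write $\eta=(\omega\cdot\eta)\omega+\eta^\perp$. Then $M=\frac12|\omega-\eta|^2-\gamma(\omega)\gamma(\eta^\perp)$. After division by $|\omega-\eta|^{\nu+2}$, both terms are absolutely integrable in $\eta$. The first has integral $\kappa/2$, and the second is odd in $\eta^\perp$.
\end{proof}

For $a\in\R^n$ and $\lambda>0$ let
$$
f_{a,\lambda}(x):=\lambda^{-m/2}f((x-a)/\lambda)\,,
$$
and let $F_{a,\lambda}$ be its Kelvin transform. By Lemma \ref{lem:kelvin}, the map $F\mapsto F_{a,\lambda}$ preserves $\cE$ and the $L^p$ norm. We call $F\in L^r(\Sph^n,\C^N)$ \emph{$r$-centered} if
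$$
\int\omega_j\,|F(\omega)|^r\,d\sigma(\omega)=0\qquad\text{for}\ j=1,\ldots,n+1\,.
$$
Part (1) of the next lemma is Hersch's lemma \cite{He}, and part (2) is the observation used in \cite{HY}.

\begin{lemma}\label{lem:center}
\begin{enumerate}
\item If $0\not\equiv F\in L^p$, then $F_{a,\lambda}$ is $p$-centered for some $(a,\lambda)$.
\item If $r>p$ and $F\in L^r$ maximizes $\cE(F)/\|F\|_r^2$, then $F$ is $r$-centered.
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts use the weight
$$
w_{a,\lambda}:=\frac{1+|\lambda x+a|^2}{\lambda(1+|x|^2)}=z_0+z\cdot\omega\,,\qquad\omega=\cS(x)\,,
$$
where
$$
z_0=\frac{1+|a|^2+\lambda^2}{2\lambda}\,,\qquad z=\Big(a,\frac{1+|a|^2-\lambda^2}{2\lambda}\Big),\qquad z_0^2-|z|^2=1\,.
$$
We have $w_{0,1}=1$. At $(a,\lambda)=(0,1)$ the derivatives of $w_{a,\lambda}$ with respect to $a_j$ and $\lambda$ are $\omega_j$ and $-\omega_{n+1}$.

(1) Normalize $\|F\|_p=1$ and let $L_F(a,\lambda):=\int\log w_{a,\lambda}\,|F|^p\,d\sigma$. Choose $\eps>0$ such that every cap $\{\omega:\omega\cdot v<-1+\eps\}$, $v\in\Sph^n$, has mass at most $1/4$ with respect to $|F|^pd\sigma$. Outside the cap with $v=z/|z|$ we have $w_{a,\lambda}\geq\eps z_0$, and everywhere $w_{a,\lambda}\geq1/(2z_0)$. For $\eps z_0\geq1$ it follows that
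$$
L_F(a,\lambda)\geq\tfrac34\log(\eps z_0)-\tfrac14\log(2z_0)\,.
$$
Since $z_0\to\infty$ when $(a,\lambda)$ leaves every compact subset of $\R^n\times(0,\infty)$, the function $L_F$ has a minimum point $(a_0,\lambda_0)$. The definition of the weight gives
$$
L_F(\lambda a_0+a,\lambda\lambda_0)=L_{F_{a_0,\lambda_0}}(a,\lambda)+L_F(a_0,\lambda_0)\,.
$$
So $L_{F_{a_0,\lambda_0}}$ is minimal at $(0,1)$. Its gradient vanishes there, which says that $F_{a_0,\lambda_0}$ is $p$-centered.

(2) Let $\varrho:=n(r/p-1)>0$. Then $|\Sph^n|\,\|F\|_r^r=\int_{\R^n}|f|^rJ^{-\varrho}\,dx$, and a change of variables yields
$$
\|F_{a,\lambda}\|_r^r=\int w_{a,\lambda}^{\varrho}\,|F|^r\,d\sigma\,.
$$
By \eqref{eq:const} the maximal value of the quotient is positive. Hence $\cE(F_{a,\lambda})=\cE(F)>0$, and $\|F_{a,\lambda}\|_r^r$ is minimal at $(0,1)$. Differentiation gives the claim.
\end{proof}

\section{The second variation}\label{sec:second}

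From now on we assume \eqref{eq:range}. Let $p\leq r<2$. We call $F\in L^r(\Sph^n,\C^N)$ \emph{$r$-stable} if $\cE(F)>0$ and if, for every bounded measurable $A:\Sph^n\to\C^{N\times N}$,
$$
\frac{\cE((1+tA)F)}{\|(1+tA)F\|_r^2}\leq\frac{\cE(F)}{\|F\|_r^2}+o(t^2)\qquad\text{as}\ t\to0\,.
$$
The aim of this section is the following estimate.

\begin{proposition}\label{prop:key}
There is a constant $C$, depending only on $n$ and $s$, such that for all $p\leq r<2$ and all $r$-stable, $r$-centered $F$,
$$
\big(1-C(r-p)\big)\,\cE(F)\leq\tfrac\kappa2\,|\overline F|^2\,.
$$
\end{proposition}

We prepare the proof with three lemmas. The first one makes stability explicit for a class of multipliers.

\begin{lemma}\label{lem:second}
Let $F$ be $r$-stable with $\|F\|_r=1$. Let $A=u+T$, where $u$ is a bounded real function with $\int u|F|^r\,d\sigma=0$ and $T$ is a bounded function with values in the anti-Hermitian matrices. Then
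$$
\cE(AF)\leq\cE(F)\int\big((r-1)u^2+\|T\|^2\big)|F|^r\,d\sigma\,.
$$
\end{lemma}

\begin{proof}
Denote the last integral by $X$. Since $\operatorname{Re}\langle F,TF\rangle=0$, we have pointwise
$$
|(1+tA)F|^2\leq\big(1+2tu+t^2(u^2+\|T\|^2)\big)|F|^2\,.
$$
Raising this to the power $r/2$ gives
$$
|(1+tA)F|^r\leq\Big(1+rtu+\frac r2\,t^2\big((r-1)u^2+\|T\|^2\big)+O(|t|^3)\Big)|F|^r\,,
$$
with a remainder that is uniform on $\Sph^n$. Therefore $\|(1+tA)F\|_r^2\leq1+t^2X+O(|t|^3)$. Averaging the stability inequality over $t$ and $-t$, we obtain
$$
\cE(F)+t^2\cE(AF)\leq\cE(F)(1+t^2X)+o(t^2)\,.
$$
Dividing by $t^2$ and letting $t\to0$ proves the lemma.
\end{proof}

We shall apply this to the constant matrices $\gamma_j\gamma_k$ and to
$$
A_j(\omega):=(m+1)\,\omega_j-\gamma(\omega)\gamma_j\,,\qquad j=1,\ldots,n+1\,.
$$
To explain the second choice, we note that $A_j$ is the derivative with respect to $z_j$, at $z=0$, of $\gamma(\omega)\gamma(\omega-z)|\omega-z|^{-m-1}$. Up to the factor $\gamma(\omega)$, this is the weight of the Kelvin transform with center $z$.

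The outcome is expressed through the scalar form
$$
\cI(F):=\iint\frac{\langle F(\omega),F(\eta)\rangle}{|\omega-\eta|^{\nu}}\,d\sigma(\omega)\,d\sigma(\eta)\,,
$$
which we also use for $\C^{2N}$-valued functions. It is continuous on $L^p$, since $|\omega-\eta|^{-\nu}\leq2|\omega-\eta|^{s-n}$. We write $\gamma F$ for the function $\omega\mapsto\gamma(\omega)F(\omega)$.

\begin{lemma}\label{lem:algebra}
For all $F\in L^p(\Sph^n,\C^N)$,
\begin{align}
\sum_{j,k=1}^{n+1}\cE(\gamma_j\gamma_kF)&=(n-3)^2\,\cE(F)+4(n-1)\,\cI(F)\,,\label{eq:id1}\\
\sum_{j=1}^{n+1}\cE(A_jF)&=(m^2-n+2)\,\cE(F)-\frac{(m-1)^2}2\,\cI(F)+\frac{(m+1)^2}2\,\cI(\gamma F)\,.\label{eq:id2}
\end{align}
\end{lemma}

\begin{proof}
Fix $\omega,\eta\in\Sph^n$ and write $M=M(\omega,\eta)$ and $d=|\omega-\eta|$, so that $\omega\cdot\eta=1-d^2/2$. The anticommutation relations give $\sum_j\gamma_j\gamma(\eta)\gamma_j=(1-n)\gamma(\eta)$, and then
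$$
\sum_j\gamma_j\gamma(\omega)\gamma(\eta)\gamma_j=2\gamma(\eta)\gamma(\omega)+(n-1)\gamma(\omega)\gamma(\eta)=4\,\omega\cdot\eta+(n-3)\gamma(\omega)\gamma(\eta)\,.
$$
Hence
\begin{equation}\label{eq:contract}
\sum_j\gamma_jM\gamma_j=(n-3)M+2d^2\,.
\end{equation}
Applying this twice, we find
$$
\sum_{j,k}\gamma_k\gamma_jM\gamma_j\gamma_k=(n-3)^2M+4(n-1)d^2\,,
$$
which implies \eqref{eq:id1}.

Next, we have
$$
M\gamma(\eta)\gamma(\omega)=\gamma(\eta)\gamma(\omega)M=-M^*\,,\qquad\gamma(\omega)M\gamma(\eta)=-M\,.
$$
Expanding the product and using \eqref{eq:M} and \eqref{eq:contract}, we get
\begin{align*}
\sum_jA_j(\omega)^*MA_j(\eta)&=(m+1)^2(\omega\cdot\eta)M+2(m+1)M^*-\sum_j\gamma_jM\gamma_j\\
&=(m^2-n+2)M-\frac{(m+1)^2}2\,d^2M+2m\,d^2\,.
\end{align*}
We divide by $d^{\nu+2}$ and integrate against $F(\omega)$ and $F(\eta)$. The kernel $M/d^\nu$ contributes $\cI(F)-\cI(\gamma F)$. This proves \eqref{eq:id2}.
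\end{proof}

It remains to compare $\cI(\gamma F)$ with $\cI(F)$. Let
$$
\eps_k:=\frac{\nu+2k}{2n-\nu+2k}\,,\qquad k=0,1,2,\ldots
$$
Since $0\leq\nu<n$, we have $0\leq\eps_0<\eps_1<\ldots<1$.

\begin{lemma}\label{lem:spectral}
For all $F\in L^p(\Sph^n,\C^{2N})$ we have $\cI(F)=\kappa|\overline F|^2+\cI(F-\overline F)$, $\cI(F-\overline F)\geq0$ and
$$
\cI(\gamma F)\geq\eps_0\,\cI(F)+(\eps_1-\eps_0)\,\cI(F-\overline F)\,.
$$
\end{lemma}

\begin{proof}
By continuity we may assume that $F\in L^2$. Let $\mathcal H_\ell$ be the space of $\C^{2N}$-valued spherical harmonics of degree $\ell$. By the Funk--Hecke formula \cite[Section 4]{FL}, the operator with kernel $|\omega-\eta|^{-\nu}$ acts on $\mathcal H_\ell$ as multiplication by $\kappa e_\ell$, where
$$
e_0=1\,,\qquad e_{\ell+1}=\eps_\ell\,e_\ell\,.
$$
(For $\nu=0$ this is obvious.) The first two assertions follow.

For the third we use the Fischer decomposition of Clifford analysis \cite{DSS}, whose short proof we recall. Let $\partial:=\sum_j\gamma_j\partial_j$ on $\R^{n+1}$, so that $\partial^2=\Delta$. Let $\mathcal M_k$ be the space of homogeneous polynomials $P$ of degree $k$ with $\partial P=0$. For such $P$,
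$$
\Delta P=0\,,\qquad\Delta(\gamma(z)P)=0\,,\qquad\partial(\gamma(z)P)=(n+1+2k)P\,.
$$
So, after restriction to the sphere, $\mathcal M_k\subset\mathcal H_k$ and $\gamma\mathcal M_k\subset\mathcal H_{k+1}$.

If $Y$ is a homogeneous harmonic polynomial of degree $\ell\geq1$, then $Q:=\partial Y/(n+2\ell-1)$ lies in $\mathcal M_{\ell-1}$ and $Y-\gamma(z)Q$ lies in $\mathcal M_\ell$. Thus $\mathcal H_\ell=\mathcal M_\ell+\gamma\mathcal M_{\ell-1}$. The two summands are orthogonal, because multiplication by $\gamma(\omega)$ is unitary and maps them into $\mathcal H_{\ell+1}$ and $\mathcal H_{\ell-1}$, respectively.

We therefore have an orthogonal expansion $F=\sum_{k\geq0}(P_k+\gamma Q_k)$ with $P_k,Q_k\in\mathcal M_k$ and $P_0=\overline F$, and
\begin{align*}
\cI(F)&=\kappa\sum_{k\geq0}\big(e_k\|P_k\|_2^2+e_{k+1}\|Q_k\|_2^2\big)\,,\\
\cI(\gamma F)&=\kappa\sum_{k\geq0}\big(e_{k+1}\|P_k\|_2^2+e_k\|Q_k\|_2^2\big)\,.
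\end{align*}
Now $e_1=\eps_0e_0$. Moreover $e_{k+1}\geq\eps_1e_k$ for $k\geq1$, and $e_k\geq\eps_1e_{k+1}$ for $k\geq0$. Hence $\cI(\gamma F)\geq\eps_0\kappa|\overline F|^2+\eps_1\cI(F-\overline F)$, which is the third assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
We may assume that $\|F\|_r=1$.

\emph{Step 1. A lower bound on $\cE(F)$.} For $j\neq k$ the matrix $\gamma_j\gamma_k$ is anti-Hermitian and unitary. So $\cE(\gamma_j\gamma_kF)\leq\cE(F)$ by Lemma \ref{lem:second}. For $j=k$ this holds with equality. Summing and using \eqref{eq:id1}, we get
$$
4(n-1)\,\cI(F)\leq\big((n+1)^2-(n-3)^2\big)\cE(F)=8(n-1)\,\cE(F)\,.
$$
That is,
\begin{equation}\label{eq:lower}
\cI(F)\leq2\,\cE(F)\,.
\end{equation}

\emph{Step 2. An upper bound on $\cE(F)$.} Write $A_j=m\omega_j+T_j$ with $T_j:=\omega_j-\gamma(\omega)\gamma_j$. Then $T_j^*=-T_j$ and $T_j^*T_j=1-\omega_j^2$. Since $F$ is $r$-centered, Lemma \ref{lem:second} applies to $A_j$. Summation over $j$ gives
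$$
\sum_j\cE(A_jF)\leq\big((r-1)m^2+n\big)\,\cE(F)\,.
$$
Because $pm=2n$ and $\theta=m^2-nm-n+1$, we have
$$
m^2-n+2-\big((r-1)m^2+n\big)=2\theta-(r-p)m^2\,.
$$
With \eqref{eq:id2} we therefore obtain
$$
\big(2\theta-(r-p)m^2\big)\,\cE(F)\leq\frac{(m-1)^2}2\,\cI(F)-\frac{(m+1)^2}2\,\cI(\gamma F)\,.
$$
We insert the bound from Lemma \ref{lem:spectral}. Since $\eps_0=(2n-m-1)/(m+1)$,
$$
\frac{(m-1)^2}2-\frac{(m+1)^2}2\,\eps_0=m^2-nm-n+1=\theta\,.
$$
Setting $\delta:=\frac12(m+1)^2(\eps_1-\eps_0)>0$, we arrive at
\begin{equation}\label{eq:upper}
2\theta\,\cE(F)+\delta\,\cI(F-\overline F)\leq\theta\,\cI(F)+(r-p)m^2\,\cE(F)\,.
\end{equation}

\emph{Step 3. Conclusion.} Since $\theta>0$, inequalities \eqref{eq:lower} and \eqref{eq:upper} imply
$$
\delta\,\cI(F-\overline F)\leq(r-p)m^2\,\cE(F)\,.
$$
We now drop the second term on the left side of \eqref{eq:upper}, which is nonnegative. On the right side we use $\cI(F)=\kappa|\overline F|^2+\cI(F-\overline F)$ and the bound just obtained. This gives
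$$
\cE(F)\leq\frac\kappa2\,|\overline F|^2+\frac{m^2}2\Big(\frac1\theta+\frac1\delta\Big)(r-p)\,\cE(F)\,,
$$
as claimed.
\end{proof}

\begin{remark}
The condition $s\leq n-1$ is used only to have $e_\ell\geq0$ in Lemma \ref{lem:spectral}. The condition $\theta>0$ is used only in Step 3.
\end{remark}

\section{The sharp inequality}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replacing $f(x)$ by $f(-x)$ changes the sign of the double integral in \eqref{eq:hls} and exchanges the two signs in \eqref{eq:opt}. So it suffices to prove the upper bound and to find its cases of equality. By Lemma \ref{lem:kelvin} and $1-2/p=-s/n$, this bound is equivalent to
\begin{equation}\label{eq:sphere}
\cE(F)\leq\tfrac\kappa2\,\|F\|_p^2\qquad\text{for all}\ F\in L^p(\Sph^n,\C^N)\,.
\end{equation}

\emph{Step 1. Subcritical maximizers.} Let $p<r<2$ and let $r'$ be the dual exponent. We claim that
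$$
E_r:=\sup\{\cE(F):\ \|F\|_r\leq1\}
$$
is finite and attained.

Split the kernel of $\cE$ according to whether $|\omega-\eta|\geq\eps$ or $|\omega-\eta|<\eps$. The first part is bounded, so it defines a compact operator from $L^r$ to $L^{r'}$. By Young's inequality, the second part defines an operator of norm at most
$$
\Big(\int_{|\omega-\eta|<\eps}|\omega-\eta|^{-(n-s)r'/2}\,d\sigma(\eta)\Big)^{2/r'}.
$$
This tends to zero with $\eps$, since $r'<q$. Therefore $\cE$ is weakly continuous on the unit ball of $L^r$, and the claim follows. By \eqref{eq:const} we have $E_r\geq\kappa/2>0$, so a maximizer has norm one.

\emph{Step 2. Proof of the inequality.} A maximizer $F$ for $E_r$ is $r$-stable, and it is $r$-centered by Lemma \ref{lem:center}. Since $|\overline F|\leq\|F\|_r=1$, Proposition \ref{prop:key} yields
$$
\big(1-C(r-p)\big)E_r\leq\tfrac\kappa2\,.
$$
For an arbitrary bounded function $F$ we can thus let $r\searrow p$ in $\cE(F)\leq E_r\|F\|_r^2$ and obtain \eqref{eq:sphere}. The general case follows by density.

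\emph{Step 3. Cases of equality.} By \eqref{eq:const}, constants give equality in \eqref{eq:sphere}. Translating and dilating, we see that all functions \eqref{eq:opt} with the upper sign give equality.

Conversely, let $F\not\equiv0$ give equality. By Lemma \ref{lem:center} we may assume, after a translation and a dilation of $f$, that $F$ is $p$-centered. Being a maximizer, it is $p$-stable. Proposition \ref{prop:key} with $r=p$ gives
$$
\tfrac\kappa2\,\|F\|_p^2=\cE(F)\leq\tfrac\kappa2\,|\overline F|^2\,.
$$
Since $z\mapsto|z|^p$ is strictly convex, Jensen's inequality shows that $F$ is constant. Undoing \eqref{eq:kelvin}, the translation and the dilation, we obtain \eqref{eq:opt}.
\end{proof}

\section{Classification of stable solutions}\label{sec:class}

\begin{proof}[Proof of Theorem \ref{thm:class}]
For $\psi\in L^q$ let $f=|\psi|^{q-2}\psi$, so that $\psi=|f|^{p-2}f$. By Lemma \ref{lem:integral}, $\psi$ is a weak solution of \eqref{eq:crit} if and only if $\psi=\cG_s*f$. By Lemma \ref{lem:kelvin}, this is the same as
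\begin{equation}\label{eq:EL}
\frac2{\kappa\Lambda}\,\cE(\tilde F,F)=\int\langle\tilde F,|F|^{p-2}F\rangle\,d\sigma\qquad\text{for all}\ \tilde F\in L^p(\Sph^n,\C^N)\,.
\end{equation}

\emph{Step 1. The bubbles.} In view of \eqref{eq:const}, a constant $\zeta\neq0$ solves \eqref{eq:EL} if and only if $|\zeta|^{2-p}=\Lambda$. The corresponding spinor is
$$
\psi=\Lambda^{(n-s)/(2s)}\,J^{(n-s)/2}\,U\xi\,,\qquad\xi=\zeta/|\zeta|\,.
$$
Its translates and dilates are the spinors \eqref{eq:bubble}. So these are solutions, and they satisfy $\int|\psi|^q\,dx=\Lambda^{n/s}|\Sph^n|=S_{n,s}^{n/s}$. In particular, (3) implies (1).

\emph{Step 2. The energy bound.} For a nontrivial solution we have
$$
\int_{\R^n}\langle f,\cG_s*f\rangle\,dx=\|f\|_p^p=\int_{\R^n}|\psi|^q\,dx\,,
$$
and so $\cQ(f)=(\int|\psi|^q\,dx)^{-s/n}$. Theorem \ref{thm:main} now gives the lower bound. If equality holds, then $f$ maximizes $\cQ$. Hence (1) implies (2).

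\emph{Step 3. Stable solutions.} Assume (2). Stability is preserved by translations and dilations, so we may assume that $F$ is $p$-centered. Under \eqref{eq:kelvin} a multiplier $A$ on $\R^n$ corresponds to the multiplier $U^*AU$ on the sphere. Thus $F$ is $p$-stable, and Proposition \ref{prop:key} gives $\cE(F)\leq\frac\kappa2|\overline F|^2$.

We test \eqref{eq:EL} with $\tilde F=F-\overline F$. Using \eqref{eq:const} and the fact that $\tilde F$ has mean zero, we find
$$
\int\big\langle F-\overline F,\,|F|^{p-2}F-|\overline F|^{p-2}\overline F\big\rangle\,d\sigma=\frac2{\kappa\Lambda}\Big(\cE(F)-\frac\kappa2|\overline F|^2\Big)\leq0\,.
$$
By strict convexity of $z\mapsto|z|^p$, the real part of the integrand is positive wherever $F\neq\overline F$, and it vanishes elsewhere. Hence $F$ is constant, and (3) follows from Step 1.
\end{proof}

\section{Zero modes and eigenvalues}\label{sec:zero}

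\begin{proof}[Proof of Corollary \ref{cor:zero}]
Let $v(x):=\|V(x)\|$. By H\"older's inequality,
\begin{equation}\label{eq:holder}
\|v^{1/2}\chi\|_p^2\leq\|v\|_{n/s}\,\|\chi\|_2^2\qquad\text{for all}\ \chi\in L^2(\R^n,\C^N)\,.
\end{equation}
Hence $B\chi:=v^{1/2}\,\cG_s*(v^{1/2}\chi)$ defines a bounded self-adjoint operator on $L^2$. The norm of such an operator is the supremum of $|\langle\chi,B\chi\rangle|$ over unit vectors. So Theorem \ref{thm:main} gives
$$
\|B\|\leq S_{n,s}^{-1}\,\|v\|_{n/s}\,.
$$

Let $\chi:=v^{-1/2}V\psi$ where $v>0$, and $\chi:=0$ elsewhere. Then $|\chi|\leq v^{1/2}|\psi|\in L^2$. By Lemma \ref{lem:integral}, $\psi=\cG_s*(v^{1/2}\chi)$. Consequently $\chi\neq0$ and $B\chi=v^{1/2}\psi$. This shows that $\|B\|\geq1$ and proves the inequality.

Now let $V=\pm v$ and $\|v\|_{n/s}=S_{n,s}$. Then $B\chi=\pm\chi$, so equality holds both in \eqref{eq:holder} and in \eqref{eq:hls} for $f=v^{1/2}\chi$. The first equality means that $|\chi|^2$ is proportional to $v^{n/s}$. Hence $v$ is proportional to $|f|^{2s/(n+s)}$. By the second, $f$ has the form \eqref{eq:opt}, so $v$ is proportional to $(\lambda^2+|x-a|^2)^{-s}$. The factor is determined by $\|v\|_{n/s}=\Lambda|\Sph^n|^{s/n}$.

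Conversely, the potential in the corollary has norm $S_{n,s}$ and equals $|\psi|^{q-2}$ for the solution \eqref{eq:bubble}. Reflection in the point $a$ gives a zero mode for the opposite sign.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:eig}]
Write $\cS^*g=\rho^2dx^2$. Then $\rho/J$ is bounded. Let $\phi$ be an eigenspinor of $P_s^g$ with eigenvalue $\mu$, regarded as a $\C^N$-valued function on $\R^n$. By \eqref{eq:cov}, the spinor $\psi:=\rho^{(n-s)/2}\phi$ satisfies
$$
\cD^s\psi=\mu\rho^s\psi\qquad\text{on}\ \R^n\,.
$$
Since $\phi$ is bounded, $\psi\in L^q$. Moreover,
$$
\|\mu\rho^s\|_{n/s}=|\mu|\operatorname{Vol}(\Sph^n,g)^{s/n}\,.
$$
Corollary \ref{cor:zero} gives the inequality. In case of equality it shows that $\rho$ is a multiple of $(\lambda^2+|x-a|^2)^{-1}$, so that $g$ has constant sectional curvature.

Conversely, a metric of constant sectional curvature on $\Sph^n$ is, up to scaling, isometric to the unit sphere. There the eigenvalue $\Lambda$ gives equality.
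\end{proof}

\begin{thebibliography}{99}

\bibitem{Am} {\sc B.~Ammann}, {\em The smallest Dirac eigenvalue in a spin-conformal class and cmc immersions}, Comm. Anal. Geom., 17 (2009), pp.~429--479.

\bibitem{Ba} {\sc C.~B\"ar}, {\em Lower eigenvalue estimates for Dirac operators}, Math. Ann., 293 (1992), pp.~39--46.

\bibitem{BM} {\sc B.~Bieganowski and J.~Mederski}, {\em Explicit counterexamples to Frank--Loss optimizer conjectures for critical Dirac and vector Sobolev inequalities}, arXiv:2610.15787.

\bibitem{BF} {\sc W.~Borrelli and R.~L. Frank}, {\em Sharp decay estimates for critical Dirac equations}, Trans. Amer. Math. Soc., 373 (2020), pp.~2045--2070.

\bibitem{BMW} {\sc W.~Borrelli, A.~Malchiodi, and R.~Wu}, {\em Ground state Dirac bubbles and Killing spinors}, Comm. Math. Phys., 383 (2021), pp.~1151--1180.

\bibitem{BO} {\sc T.~Branson and B.~{\O}rsted}, {\em Spontaneous generation of eigenvalues}, J. Geom. Phys., 56 (2006), pp.~2261--2278.

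\bibitem{CY} {\sc S.-Y.~A. Chang and P.~C. Yang}, {\em Extremal metrics of zeta function determinants on 4-manifolds}, Ann. of Math., 142 (1995), pp.~171--212.

\bibitem{DSS} {\sc R.~Delanghe, F.~Sommen, and V.~Sou\v{c}ek}, {\em Clifford algebra and spinor-valued functions}, Kluwer, Dordrecht, 1992.

\bibitem{ES} {\sc D.~Eelbode and V.~Sou\v{c}ek}, {\em Conformally invariant powers of the Dirac operator in Clifford analysis}, Math. Methods Appl. Sci., 33 (2010), pp.~1558--1570.

\bibitem{Fi} {\sc M.~Fischmann}, {\em On conformal powers of the Dirac operator on spin manifolds}, Arch. Math. (Brno), 50 (2014), pp.~237--253.

\bibitem{FL} {\sc R.~L. Frank and E.~H. Lieb}, {\em A new, rearrangement-free proof of the sharp Hardy--Littlewood--Sobolev inequality}, in Spectral theory, function spaces and inequalities, vol.~219 of Oper. Theory Adv. Appl., Birkh\"auser, Basel, 2012, pp.~55--67.

\bibitem{FLo1} {\sc R.~L. Frank and M.~Loss}, {\em Which magnetic fields support a zero mode?}, J. Reine Angew. Math., 788 (2022), pp.~1--36.

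\bibitem{FLo2} {\sc R.~L. Frank and M.~Loss}, {\em A sharp criterion for zero modes of the Dirac equation}, arXiv:2201.03610.

\bibitem{GMP} {\sc C.~Guillarmou, S.~Moroianu, and J.~Park}, {\em Bergman and Calder\'on projectors for Dirac operators}, J. Geom. Anal., 24 (2014), pp.~298--336.

\bibitem{HY} {\sc F.~Hang and P.~C. Yang}, {\em A simpler proof of Frank and Lieb's sharp inequality on the Heisenberg group}, preprint, 2022.

\bibitem{He} {\sc J.~Hersch}, {\em Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A-B, 270 (1970), pp.~A1645--A1648.

\bibitem{Hi} {\sc O.~Hijazi}, {\em A conformal lower bound for the smallest eigenvalue of the Dirac operator and Killing spinors}, Comm. Math. Phys., 104 (1986), pp.~151--162.

\bibitem{HS} {\sc J.~Holland and G.~Sparling}, {\em Conformally invariant powers of the ambient Dirac operator}, preprint, 2001.

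\bibitem{Is} {\sc T.~Isobe}, {\em Nonlinear Dirac equations with critical nonlinearities on compact Spin manifolds}, J. Funct. Anal., 260 (2011), pp.~253--307.

\bibitem{Li} {\sc E.~H. Lieb}, {\em Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities}, Ann. of Math., 118 (1983), pp.~349--374.

\bibitem{Ma} {\sc A.~Maalaoui}, {\em Conformal fractional Dirac operator and fractional spinorial Yamabe problem}, preprint, 2025.

\bibitem{Se} {\sc J.~Seo}, {\em Sharp Dirac--Sobolev inequalities in low dimensions}, arXiv:2611.37607.

\bibitem{St} {\sc E.~M. Stein}, {\em Singular integrals and differentiability properties of functions}, Princeton University Press, Princeton, NJ, 1970.

\bibitem{WZ1} {\sc G.~Wang and M.~Zhang}, {\em Stability of spinorial Sobolev inequalities on $\Sph^n$}, arXiv:2508.09047.

\bibitem{WZ2} {\sc G.~Wang and M.~Zhang}, {\em The sharp curl-Sobolev inequality}, arXiv:2607.23827.

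\end{thebibliography}

\end{document}
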